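\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\ut}{\underline t}
\newcommand{\D}{\mathcal D}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Optimal Rates in Kac's Program for the Landau Equation]{Optimal Uniform-in-Time Rates in Kac's Program for the Landau Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the order of the error in Kac's particle approximation of the spatially homogeneous Landau equation, for all potentials $\gamma\in[-3,1]$, including the Coulomb one. The initial density is bounded and has finite Fisher information and finite moments of all orders. We prove that the unnormalized relative entropy of the $N$-particle law with respect to the tensorized solution is bounded independently of $N$ and of $t\ge1/N$, and of $t\ge0$ if the datum has a mild lower bound. Tested against H\"older functions, the marginals converge at the rate $1/N$, uniformly in $t\ge0$. Both orders are optimal. The main tool is an inequality showing that events which are rare for independent particles are rare for Kac's system.
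\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1956 Kac \cite{Kac} proposed to obtain spatially homogeneous kinetic equations as limits of conservative Markov processes of $N$ particles. For the Landau equation, the natural process is the grazing limit of his collision model \cite{MPS,Car}. Its convergence in the Coulomb case was established in 2025, without a rate, by Feng--Wang \cite{FW1} and, for a regularized system, by Tabary \cite{Tab}. The first rates were obtained very recently in \cite{FW2}. They deteriorate with time, and their uniform-in-time version is slower than any power of $N$. In this article we find the optimal rates and show that they hold uniformly in time.

\subsection{Landau Equation}

Fix $\gamma\in[-3,1]$. For $v,w\in\R^3$ we always write $z=v-w$, and we set
\[
a(z)=|z|^\gamma(|z|^2\Id-z\otimes z),\qquad b=\nabla\cdot a=-2|z|^\gamma z,\qquad
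L_{12}=(\nabla_v-\nabla_w)\cdot a(z)(\nabla_v-\nabla_w).
\]
The Landau equation is
\begin{equation}\label{landau}
\partial_tf=\int L_{12}(f\otimes f)\ud w=\nabla\cdot(\bar a\nabla f-\bar bf)=\bar a:\nabla^2f-\bar cf,
\end{equation}
where $\bar a=a*f$, $\bar b=b*f$ and $\bar c=\nabla\cdot\bar b\le0$. In the Coulomb case $\gamma=-3$ one has $\bar c=-8\pi f$. Let $\jp v=(1+|v|^2)^{1/2}$, let $M$ be the standard Gaussian density, and put $I(g)=\int|\nabla g|^2/g$ and $H(g|h)=\int g\log(g/h)$. Neither functional is normalized by the dimension. Our standing assumption on the probability density $f_0$ is
\begin{equation}\label{A}
f_0\in L^\infty,\quad I(f_0)<\infty,\quad \int\jp v^mf_0<\infty\ \text{ for all }m,\quad \int vf_0=0,\quad\int|v|^2f_0=3.
\end{equation}
Compactly supported data are allowed.

We use the following known facts, which come from \cite{GS,Ji,CDH,DV,Sil,Vil} and are collected in \cite[Remark 1.2, Sections 3.1 and 5]{FW1}. Equation \eqref{landau} has a unique global bounded solution. It is smooth and positive for $t>0$, continuous in $L^1$ up to $t=0$, and conserves mass, momentum and energy. For all $t\ge0$ and all $m$,
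\begin{equation}\label{known}
\|f_t\|_{L^\infty}\le C,\quad I(f_t)\le I(f_0),\quad \int\jp v^mf_t\le C_m(1+t),\quad \bar a\ge c\jp v^\gamma\Id .
\end{equation}
With $u_t=\nabla\log(f_t/M)$, the $H$-theorem reads
\begin{equation}\label{Hthm}
\frac{\ud}{\ud t}H(f_t|M)=-\frac12\D_t(u_t),\qquad \D_t(X):=\iint a(z):(X(v)-X(w))^{\otimes2}f_t(v)f_t(w).
\end{equation}

\subsection{Particle System and Master Equation}

Let $L_{ij}$ be the operator $L_{12}$ acting on $(v_i,v_j)$. The law of Kac's system solves
\begin{equation}\label{master}
\partial_tF_N=\mathcal L_NF_N:=\frac1N\sum_{i<j}L_{ij}F_N,\qquad F_N(0)=f_0^{\otimes N},\qquad N\ge2.
\end{equation}
Its $k$-particle marginal is denoted by $F_{N,k}$.

The solution is constructed by regularization. Take a smooth convex function $\mu$ on $[0,\infty)$, constant near $0$ and equal to $x$ for $x\ge1$. Define $a_\eps$ and $\mathcal L_N^\eps$ by replacing the factor $|z|^\gamma$ with $(\eps\mu(|z|/\eps))^\gamma$. Since $|z|^2\Id-z\otimes z=\sum_l(e_l\times z)^{\otimes2}$, the operator $\mathcal L_N^\eps$ is a sum of squares of smooth divergence-free vector fields which annihilate $\sum v_i$ and $\sum|v_i|^2$. It therefore generates a symmetric Markov semigroup which preserves $C_c^\infty$.

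As $\eps\to0$, the weak limits of $e^{t\mathcal L_N^\eps}f_0^{\otimes N}$ are bounded weak solutions of \eqref{master}. They thus coincide with the solution considered in \cite{CG,FW1}, although our proofs apply to any such limit and do not use uniqueness. The law of $(\sum v_i,\sum|v_i|^2)$ under $F_N(t)$ does not depend on $t$, and
\begin{equation}\label{knownN}
F_N(t)\le\|f_0\|_{L^\infty}^N,\qquad I(F_N(t))\le NI(f_0).
\end{equation}
The second bound follows from the theorem of Guillen--Silvestre \cite{GS}; see \cite{CG,Tab} and \cite[Appendix A]{FW1}.

\subsection{Main Results}

Constants depend on $\gamma$, on $f_0$ and on the indicated parameters, but never on $N$ or on time. We set
\[
\tau=N^{-7/4},\qquad t^*=t\ \text{ if }t\ge1/N,\qquad t^*=t+\tau\ \text{ if }0\le t<1/N.
\]

\begin{thm}[Bounded Relative Entropy]\label{thm:ent}
Let $\gamma\in[-3,1]$ and assume \eqref{A}. Then
\[
\sup_{N\ge2}\ \sup_{t\ge0}\ H\big(F_N(t)\,\big|\,f_{t^*}^{\otimes N}\big)<\infty .
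\]
If $f_0\ge e^{-C\jp v^n}$ for some $C$ and $n$, the same holds with $t$ in place of $t^*$. In all cases,
\[
\sup_{t\ge0}\|F_{N,k}(t)-f_t^{\otimes k}\|_{L^1}\le C\sqrt{k/N},\qquad 1\le k\le N.
\]
\end{thm}

For fixed $k$ the convergence is faster. For a function $\varphi$ on $\R^d$, put
\[
\|\varphi\|_{\alpha,m}=\sup_x\,\jp x^{-m}\|\varphi\|_{C^\alpha(B(x,1))}.
\]

\begin{thm}[Sharp Propagation of Chaos]\label{thm:rate}
Let $\gamma\in[-3,1]$ and assume \eqref{A}. For all $k\ge1$, $\alpha\in(0,1)$ and $m\ge0$,
\[
\sup_{t\ge0}\Big|\int\big(F_{N,k}(t)-f_t^{\otimes k}\big)\varphi\Big|\le\frac{C_{k,\alpha,m}}N\|\varphi\|_{\alpha,m}.
\]
Moreover, uniformly in $t\ge0$ and for every $\delta>0$,
\[
W_1(F_{N,k},f^{\otimes k})+\|F_{N,k}-F_{N,1}^{\otimes k}\|_{L^1}\le\frac{C_k}N,\qquad
\|F_{N,k}-f^{\otimes k}\|_{L^1}\le\frac{C_{k,\delta}}{N^{1-\delta}}.
\]
\end{thm}

Both results rest on the following comparison of the two $N$-particle laws.

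\begin{thm}[Transfer of Rare Events]\label{thm:transfer}
Let $\gamma\in[-3,1]$ and assume \eqref{A}. For every $K>0$ there are $\theta>0$ and $C$ such that, for all $N\ge2$, $t\ge0$ and Borel sets $A\subset\R^{3N}$,
\[
\int_AF_N(t)\le C\Big(\int_Af_{t^*}^{\otimes N}\Big)^\theta+CN^{-K}.
\]
\end{thm}

\begin{rmk}[Optimality]
Write $m_4(g)=\int|v|^4g$, and fix $t>0$ with $m_4(f_t)\ne m_4(f_0)$. By Lemma \ref{relax}, all large $t$ qualify as soon as $m_4(f_0)\ne15$. The variable $N^{-1/2}\sum(|v_i|^2-3)$ is asymptotically Gaussian, with variance $m_4(f_0)-9$ under $F_N(t)$ and $m_4(f_t)-9$ under $f_t^{\otimes N}$. Hence neither $\|F_N(t)-f_t^{\otimes N}\|_{L^1}$ nor $H(F_N(t)|f_t^{\otimes N})$ tends to zero, and the entropy bound has the optimal order. Conservation of the variance of the energy also gives
\[
\int|v_1|^2|v_2|^2\big(F_{N,2}(t)-f_t^{\otimes2}\big)=\frac{m_4(f_0)-m_4(F_{N,1}(t))}{N-1}\sim\frac{m_4(f_0)-m_4(f_t)}N.
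\]
So the rate $1/N$ in Theorem \ref{thm:rate} cannot be improved.
\end{rmk}

\begin{rmk}[What Is Not Proved]
We assume moments of all orders, whereas the qualitative theorems of \cite{FW1,Tab} need finitely many. For fixed $k$ we lose $N^\delta$ in the $L^1$ distance to $f^{\otimes k}$, and we do not obtain an entropy bound of order $k^2/N^2$ as in \cite{Lac}. Without a lower bound on $f_0$, we do not estimate the unshifted entropy for $t<1/N$.
\end{rmk}

\subsection{Methodology}

As in \cite{BDJ,FW1}, we study a bounded solution $\Phi$ of the backward equation. Instead of expanding it into cumulants, we differentiate $Y=\int\Phi^2f^{\otimes N}$. The error term is $\int\Phi^2Wf^{\otimes N}$, where $W$ is essentially a degenerate $U$-statistic.

Up to negligible terms, the $L^q$ norm of $W$ grows linearly in $q$, with a slope given by an $L^2$ norm of its kernel. Supremum norms of the kernel appear only with negative powers of $N$ in front. The argument of Yudovich \cite{Yud} then yields $Y'\ge-C\Lambda Y\log(1/Y)$. The slope $\Lambda$ vanishes at equilibrium and is integrable on $(0,\infty)$, which is why no constant grows with time. The resulting power loss is harmless, because it acts on the probability of an arbitrary event and not on a convergence rate.

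The Coulomb singularity is treated by absorbing the pairs at distance less than $N^{-7/8}$ into their own dissipation. The logarithmic derivatives of $f$ are controlled through Harnack's inequality, so no pointwise assumption on $\log f_0$ is needed.

\subsection{Related Literature}

The closest result is \cite{FW2}. It treats $\gamma=-3$, for data with a Gaussian upper bound and $|\nabla^j\log f_0|\le C\jp v^j$, $j=1,2$, and it gives
\[
H(F_N(t)|f_t^{\otimes N})\le Ce^{Ct\sqrt{\log N}},\qquad \sup_{t\ge0}H(F_N(t)|f_t^{\otimes N})\le CNe^{-c(\log N)^{1/5}}.
\]
For $\gamma=0$ and similar data, Feng--Liu--Wang \cite{FLW} obtain the uniform-in-time bound $C_\delta N^{1/2+\delta}$. These data satisfy \eqref{A} and a Gaussian lower bound, so Theorem \ref{thm:ent} replaces each of the three bounds with a constant. For $\gamma\in[0,1]$, earlier Wasserstein rates are due to Carrapatoso \cite{Car} and Fournier--Guillin \cite{FG}. A fluctuation theorem is announced in \cite{DJ}.

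Several ideas are borrowed. Estimating a centered two-body defect under the product law goes back to Jabin--Wang \cite{JW}, and was linked to concentration in \cite{JZ}. The dissipation is used against the singularity in \cite{FW2}, through a different, $N$-body coercivity estimate. Lemmas \ref{coer} and \ref{relax} are variants of results of \cite{Des,CDH,TV}. The use of the linearized dual flow for weak errors follows \cite{MM,DT}; see also \cite{FLW}.

\subsection{Structure of the Article}

Section \ref{sec:dual} derives Theorem \ref{thm:transfer} from two propositions on the limit equation, which are proved in Section \ref{sec:key}. Theorems \ref{thm:ent} and \ref{thm:rate} are proved in Sections \ref{sec:ent} and \ref{sec:rate}.

We write $\ut=\min(1,t)$. The symbol $\|\cdot\|_p$ denotes the $L^p$ norm with respect to the relevant tensor power of $f$ at the current time, while $\|\cdot\|_{L^p}$ refers to Lebesgue measure. The letter $r$ is a large exponent which may change from line to line.

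\section{Duality Approach}\label{sec:dual}

\subsection{Two Propositions on the Limit Equation}

For a vector field $X$, set
\[
\Omega[X](v,w)=|\nabla X(v)|+|\nabla X(w)|+\frac{|X(v)-X(w)|}{|z|},\qquad
\Omega_t=\Omega[u_t]+|u_t(v)|^2+|u_t(w)|^2 .
\]
Since $L_{12}$ commutes with multiplication by $M\otimes M$,
\[
E_t:=\frac{L_{12}(f_t\otimes f_t)}{f_t\otimes f_t}=2b\cdot(u(v)-u(w))+a:\big[\nabla u(v)+\nabla u(w)+(u(v)-u(w))^{\otimes2}\big].
\]
Thus $|E_t|\le C|z|^{\gamma+2}\Omega_t$. By \eqref{landau}, $\int E_t(v,w)f_t(w)\ud w=\xi_t(v):=\partial_t\log f_t(v)$, and $\int\xi_tf_t=0$.

\begin{prop}[Integrability]\label{prop:int}
For every $p\in[1,\infty)$,
\[
\sup_{t>0}\big(\|\jp v\|_p+\ut\,\|\Omega_t\|_p\big)+\int_0^\infty\|\Omega_t\|_p\ud t<\infty .
\]
\end{prop}

\begin{prop}[Initial Layer]\label{prop:layer}
For every $K$ there are $\kappa>0$ and $C$ such that, for all measurable $\Phi:\R^{3N}\to[0,1]$,
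\[
\int\Phi f_0^{\otimes N}\le C\Big(\int\Phi^2f_\tau^{\otimes N}\Big)^\kappa+CN^{-K}.
\]
\end{prop}

We put
\[
\Xi_t=(\jp v+\jp w)^3\,\Omega_t\big(1+\sqrt{\ut\,\Omega_t}\big),\qquad \Theta_p(t)=\|\Xi_t\|_p .
\]
By Proposition \ref{prop:int} and H\"older's inequality, $\Theta_p\in L^1(0,\infty)$ for every $p$.

\subsection{Duality Formulation}

Fix $t>0$, set $T=t^*$, and define $\lambda$ by $t=\lambda(T-\tau)$. Then $0\le\lambda-1\le CN^{-3/4}$. Let $\varrho=N^{-7/8}$, with $N$ so large that $2\varrho\le1$, and let $\eps<\varrho$. Take a smooth radial function $0\le\chi\le1$, equal to $1$ for $|z|\le\varrho$ and to $0$ for $|z|\ge2\varrho$.

Given $\Phi_T\in C_c^\infty(\R^{3N})$ with values in $[0,1]$, define for $s\in[\tau,T]$
\[
\Phi_s=e^{\lambda(T-s)\mathcal L_N^\eps}\Phi_T\in[0,1],\qquad \nu_s=f_s^{\otimes N},\qquad Y(s)=\int\Phi_s^2\nu_s .
\]
In other words, the reference solution starts at time $\tau$, and the particle system runs slightly faster to make up the difference. By symmetry of the semigroup,
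\begin{equation}\label{duality}
\int\Phi_T\,e^{t\mathcal L_N^\eps}f_0^{\otimes N}=\int\Phi_\tau f_0^{\otimes N}.
\end{equation}

\begin{lemma}\label{Yprime}
We have $Y'(s)\ge-\int\Phi_s^2W_s\nu_s$, where
\[
W_s=\frac1N\sum_{i<j}h(v_i,v_j)-\sum_i\xi_s(v_i),\qquad
h=\lambda(1-\chi)E_s+\frac\lambda2\chi\,a_\eps:(u_s(v)-u_s(w))^{\otimes2}.
\]
Moreover,
\begin{equation}\label{hbound}
|h|\le C\,\Xi_s\min\big(1+|z|^{-1},N^{7/8}\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $\nabla_{ij}=\nabla_{v_i}-\nabla_{v_j}$, and evaluate $a_\eps$ and $\chi$ at $v_i-v_j$. An integration by parts gives
\[
Y'=\int\Phi^2\sum_i\xi(v_i)\,\nu+\frac\lambda N\sum_{i<j}\int\Big(2a_\eps:(\nabla_{ij}\Phi)^{\otimes2}\,\nu+a_\eps\nabla_{ij}(\Phi^2)\cdot\nabla_{ij}\nu\Big).
\]
Split the last term with $1=(1-\chi)+\chi$. On the support of $1-\chi$ we have $a_\eps=a$, and $a\nabla\chi=0$. This part therefore equals $-\int\Phi^2(1-\chi)E(v_i,v_j)\nu$. Since $a_\eps(z)z=0$, the integrand of the other part is
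\[
2\chi\Phi\,a_\eps\nabla_{ij}\Phi\cdot(u(v_i)-u(v_j))\,\nu\ge-2a_\eps:(\nabla_{ij}\Phi)^{\otimes2}\,\nu-\tfrac12\chi\Phi^2a_\eps:(u(v_i)-u(v_j))^{\otimes2}\,\nu .
\]
This proves the first claim.

The term $(1-\chi)E_s$ clearly satisfies \eqref{hbound}. On the support of $\chi$ we have $|a_\eps|\le C|z|^{-1}$. The quantity $|z|^{-1}|u(v)-u(w)|^2$ is bounded both by $2|z|^{-1}\Omega_s$ and by $2\Omega_s^{3/2}$. Finally, $\Omega_s^{1/2}\le N^{7/8}(\underline s\,\Omega_s)^{1/2}$ because $s\ge\tau$.
\end{proof}

\subsection{Moments of the Defect}

For a symmetric kernel $h$ and a reference density $f$, write
\[
h_1(v)=\int h(v,w)f(w)\ud w,\qquad h_0=\int h_1f,\qquad h^\circ=h-h_1(v)-h_1(w)+h_0,
\]
and $U[h]=N^{-1}\sum_{i<j}h^\circ(v_i,v_j)$. We use two inequalities of Gin\'e--Lata\l a--Zinn \cite[Theorem 3.3 and Section 2]{GLZ}, combined with decoupling \cite{dlPG}. For $q\ge2$, with a universal constant $C$,
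\begin{align}
\|U[h]\|_q&\le C\Big(q\|h\|_2+q^{3/2}N^{-1/2}\sup_v\|h(v,\cdot)\|_2+q^2N^{-1}\|h\|_\infty\Big),\label{GLZ1}\\
\|U[h]\|_q&\le C_q\Big(\big\|\,\|h(v,\cdot)\|_2\big\|_q+N^{-1+2/q}\|h\|_q\Big).\label{GLZ2}
\end{align}

\begin{lemma}\label{defect}
There is a constant $C_*$ with the following property. For every $K_0$ and all $N\ge N_0(K_0)$, one can write $W_s=W^\flat_s+W_s^\sharp$ with
\[
\|W_s^\flat\|_q\le q\Lambda(s)\quad(2\le q\le N^{1/20}),\qquad \|W_s^\sharp\|_1\le N^{-K_0}\Lambda(s),\qquad\int_\tau^T\Lambda\le C_*.
\]
\end{lemma}

\begin{proof}
Let $p\ge8$ be large, depending on $K_0$, and put $e=h_1-\lambda\xi$. Then
\[
W-U[h]=\Big(\lambda\frac{N-1}N-1\Big)\sum_i\xi(v_i)+\frac{N-1}N\sum_ie(v_i)-\frac{N-1}2\int ef .
\]
Since $f$ is bounded, H\"older's inequality gives $|\xi(v)|\le C\|\Xi(v,\cdot)\|_8$ and
\[
|e(v)|\le C\int_{|z|\le2\varrho}|z|^{-1}\Xi(v,w)f(w)\ud w\le C\varrho^{13/8}\|\Xi(v,\cdot)\|_8\le CN^{-5/4}\|\Xi(v,\cdot)\|_8 .
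\]
As $\xi$ is centered, the Marcinkiewicz--Zygmund inequality gives $\|\sum\xi(v_i)\|_p\le C_p\sqrt N\Theta_p$. Therefore $\|W-U[h]\|_p\le C_pN^{-1/4}\Theta_p$. Truncation splits $W-U[h]$ into a function bounded by $N^{-1/8}\Theta_p$ and a function whose norm $\|\cdot\|_1$ is at most $C_pN^{-p/8}\Theta_p$.

Next let $B=N^{1/100}\Theta_p$, $h^\flat=h\mathbf 1_{\Xi\le B}$ and $h^\sharp=h-h^\flat$. By \eqref{hbound} and Markov's inequality,
\[
\|U[h^\sharp]\|_1\le CN^2\|\Xi\mathbf 1_{\Xi>B}\|_1\le CN^{2-(p-1)/100}\Theta_p .
\]
Since $|z|^{-1}\in L^{8/3}_{\rm loc}(\R^3)$, \eqref{hbound} also gives
\[
\|h^\flat\|_2\le C\Theta_8,\qquad\sup_v\|h^\flat(v,\cdot)\|_2\le CB,\qquad\|h^\flat\|_\infty\le CBN^{7/8}.
\]
By \eqref{GLZ1}, $\|U[h^\flat]\|_q\le Cq(\Theta_8+N^{-1/20}\Theta_p)$ for $2\le q\le N^{1/20}$.

For $p$ large enough, the first two assertions thus hold with $\Lambda=C\Theta_8+C_pN^{-1/20}\Theta_p$, where $C$ does not depend on $p$. For large $N$ we have $\int\Lambda\le C\int_0^\infty\Theta_8+1=:C_*$.
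\end{proof}

\subsection{Proof of Theorem \ref{thm:transfer}}

The case $t=0$ is Proposition \ref{prop:layer}. We may assume that $N$ is large, since bounded values of $N$ are covered by increasing $C$. Put
\[
Z=\frac{Y+N^{-K_0}}{2e^2},\qquad q=\log\frac1Z .
\]
Then $2\le q\le N^{1/20}$ for large $N$. Since $0\le\Phi\le1$, Lemmas \ref{Yprime} and \ref{defect} and H\"older's inequality give
\[
-Y'\le q\Lambda Y^{1-1/q}+N^{-K_0}\Lambda\le C\Lambda Z\log(1/Z),
\]
where $C$ is a numerical constant. Hence $(\log\log(1/Z))'\le C\Lambda$, and
\[
Z(\tau)\le Z(T)^\vartheta,\qquad\vartheta=e^{-CC_*}.
\]
It is essential that $\vartheta$ does not depend on $K_0$. By \eqref{duality} and Proposition \ref{prop:layer},
\[
\int\Phi_T\,e^{t\mathcal L^\eps_N}f_0^{\otimes N}\le C\Big(\int\Phi_Tf_{t^*}^{\otimes N}+N^{-K_0}\Big)^{\kappa\vartheta}+CN^{-K}.
\]
Set $\theta=\kappa\vartheta$ and choose $K_0=K/\theta$. Let $\eps\to0$, and then let $\Phi_T$ approximate $\mathbf 1_A$. \qed

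\section{Key Functional Estimates}\label{sec:key}

\subsection{Relaxation to Equilibrium}

\begin{lemma}[Coercivity]\label{coer}
For every $t\ge0$ and every continuous vector field $X$, there are $X_0\in\R^3$ and $\beta\in\R$ such that
\[
\int\jp v^{-3}|X-X_0-\beta v|^2f_t\le C\D_t(X).
\]
\end{lemma}

\begin{proof}
Let $J(v,w)=|z\times(X(v)-X(w))|$, so that $\D:=\D_t(X)=\iint|z|^\gamma J^2f_tf_t$. Draw four independent points $w_1,\dots,w_4$ with law $f_t$. The density and its energy are bounded. So, with probability at least $1/2$, the points lie in a fixed ball and span a tetrahedron of volume at least $c$. By Markov's inequality, we can choose such points which also satisfy
\[
J(w_i,w_j)^2\le C\D,\qquad\int|v-w_j|^\gamma J(v,w_j)^2f_t\le C\D .
\]

Subtracting $X_0+\beta v$ from $X$ does not change $J$. We do so to get $X(w_1)=0$ and $X(w_2)\perp w_2-w_1$, whence $|X(w_2)|\le C\sqrt\D$. For $j=3,4$, the cross products of $X(w_j)$ with $w_j-w_1$ and $w_j-w_2$ are $O(\sqrt\D)$, so $|X(w_j)|\le C\sqrt\D$ as well.

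Any $v$ is at distance at least $c$ from three of the points. For these points,
\[
|v-w_j|^\gamma\ge c\jp v^{-3},\qquad |(v-w_j)\times X(v)|\le J(v,w_j)+C\jp v\sqrt\D .
\]
Differences of these three cross products control $|X(v)|$, because the three points are quantitatively non-collinear. Square, multiply by $\jp v^{-3}f_t$ and integrate.
\end{proof}

\begin{lemma}[Relaxation]\label{relax}
For all $m$ and $K$,
\[
H(f_t|M)+\int\jp v^m|f_t-M|\le C_{m,K}(1+t)^{-K}.
\]
In particular, the moments of $f_t$ are bounded in time. Moreover, $\int\jp v^{-3}|u_t|^2f_t\le C\D_t(u_t)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{coer} to $X=u$. Since $\int uf=0$ and $\int u\cdot vf=0$, the Cauchy--Schwarz inequality gives $|X_0|^2+\beta^2\le C\D_t(u)\int\jp v^5f_t$. Thus
\begin{equation}\label{desv}
\int\jp v^{-3}|u|^2f_t\le C\D_t(u)\int\jp v^5f_t\le C(1+t)^{1/4}\D_t(u),
\end{equation}
where we used \eqref{known} with $m=20$ and Jensen's inequality.

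Let $t\ge1$, $R=t^{1/10}$ and $g=\sqrt{f_t/M}$. By \eqref{known}, every moment of $f_t+M$ outside $B_R$ is $O(t^{-K})$ for all $K$. The measure $M$ restricted to a ball satisfies the Poincar\'e inequality with constant $1$, and $|\nabla g|^2M=|u|^2f/4$. Both $\int_{B_R}g^2M$ and $\int_{B_R}M$ equal $1+O(t^{-K})$. It follows that
\[
\int_{B_R}(g-1)^2M\le CR^3t^{1/4}\D_t(u)+C_Kt^{-K}.
\]
Since $\log g\le C\jp v^2$ and $g^2\log g^2-g^2+1\le C(1+\log_+g)(g-1)^2$, we obtain
\[
H(f_t|M)\le Ct^{3/4}\D_t(u)+C_Kt^{-K}.
\]
Averaging over $[t,2t]$ and using \eqref{Hthm} gives $H(f_{2t}|M)\le Ct^{-1/4}H(f_t|M)+C_Kt^{-K}$. By iteration, the entropy decays faster than any power of $t$. The weighted estimate follows from the Pinsker and Cauchy--Schwarz inequalities and \eqref{known}. The last claim now follows from the first inequality in \eqref{desv}.
\end{proof}

\subsection{Logarithmic Derivatives}

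Each of $\bar a$, $\bar b$ and, if $\gamma>-3$, $\bar c$ has the form $k*f$, with $k$ homogeneous of degree $d\in(-3,3]$. We claim that for some $\alpha_0>0$, whenever $|t-t'|+|v-v'|\le1$,
\begin{equation}\label{holder}
|k*f_t(v)|\le C\jp v^3,\qquad |k*f_t(v)-k*f_{t'}(v')|\le C\jp v^3(|t-t'|+|v-v'|)^{\alpha_0}.
\end{equation}
Indeed, split $k$ smoothly at distance $\eta\le1$ from the origin. The inner part contributes $O(\eta^{3+d})$. The outer part and its first two derivatives are bounded by $C\eta^{-5}\jp z^3$. By the weak form of \eqref{landau} and the moment bounds, its convolution with $f$ is Lipschitz in $(t,v)$ with constant $C\eta^{-5}\jp v^3$. It remains to optimize in $\eta$.

Given $(t_0,v_0)$, let $S=\bar a(t_0,v_0)^{1/2}$, so that $|S|+|S^{-1}|\le C\jp{v_0}^{3/2}$. The \emph{frame of size $\rho$} is the change of variables
\[
(t,v)=(t_0+\rho^2s,\ v_0+\rho Sy).
\]
By \eqref{holder}, there is $r_0$ such that the following holds for $\rho\le c\jp{v_0}^{-r_0}$, on the region $|s|\le16$, $|y|\le4$, $t\ge0$. The matrix $A=S^{-1}\bar aS^{-1}$ lies between $\frac12\Id$ and $2\Id$. The functions $A$, $\rho S^{-1}\bar b$ and, if $\gamma>-3$, $\rho^2\bar c$ have bounded H\"older norms.

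Let $Q_\sigma=(-\sigma^2,0]\times B_\sigma$. If
\[
\rho\le\rho_0(t_0,v_0):=c\min\big(\sqrt{t_0},\jp{v_0}^{-r_0}\big),
\]
then $g(s,y)=f(t,v)$ solves
\[
\partial_sg=A:\nabla^2g+\beta g\quad\text{in }Q_4,\qquad 0\le\beta=-\rho^2\bar c\le1 .
\]
When $\gamma=-3$ we have $\beta=8\pi\rho^2g$, which has a bounded H\"older norm in $Q_3$ by the Krylov--Safonov estimate. After decreasing $\alpha_0$, the interior Schauder estimates therefore apply in $Q_2$ for every $\gamma$. The Krylov--Safonov Harnack inequality gives, for $\sigma,\eta\in(0,1]$,
\begin{equation}\label{harnack}
g\le C_\eta\,g(0,0)\quad\text{on }[-\sigma^2,-\eta\sigma^2]\times\overline{B_\sigma}.
\end{equation}
We refer to \cite{KS,Lie} for these classical results.

\begin{lemma}[Lower Bound]\label{lower}
We have $f_t(v)\ge\exp(-C\jp v^r/\ut)$ for $t>0$.
\end{lemma}

\begin{proof}
Let $t'=t-\ut/2$. By the energy bound, there is $v'\in B_3$ with $f(t',v')\ge c$. Divide the segment from $(t',v')$ to $(t,v)$ into $n=\lceil C\jp v^r/\ut\rceil$ equal pieces. For $C$ and $r$ large, \eqref{harnack} with $\sigma=\eta=1$ applies to each piece, in the frame of size $\rho=(\ut/2n)^{1/2}$ at its later endpoint. Hence $f(t',v')\le C^nf(t,v)$.
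\end{proof}

\begin{lemma}[Local Regularity]\label{local}
For $\delta\in(0,1)$, let $\ell=\ell(t,v)=c_\delta\sqrt{\ut}\,\jp v^{-r}f_t(v)^\delta$, with $c_\delta$ small. On $B(v,\ell)$ we have $\frac12f_t(v)\le f_t\le2f_t(v)$ and
\[
\ell|u_t|+\ell^2|\nabla u_t|+\ell^{2+\alpha_0}[\nabla u_t]_{C^{\alpha_0}}\le C_\delta .
\]
\end{lemma}

\begin{proof}
Work in the frame of size $\rho_0$ at $(t,v)$, and put $G(\sigma)=\sup_{Q_\sigma}g$. Take a smooth $\zeta\ge0$ which vanishes on $B_{1/2}$ and equals $1$ on $\partial B_1$. On $(-\eta\sigma^2,0]\times B_\sigma$, the function $e^{-(s+\eta\sigma^2)}g$ is a subsolution of $\partial_s-A:\nabla^2$. By \eqref{harnack} and the maximum principle, it lies below the supersolution
\[
C_\eta g(0,0)+G(\sigma)\big[\zeta(y/\sigma)+C(s+\eta\sigma^2)/\sigma^2\big].
\]
Together with \eqref{harnack} at earlier times, this gives
\[
G(\sigma/2)\le C_\eta g(0,0)+C\eta\,G(\sigma),
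\]
with $C$ independent of $\eta$. Choose $\eta$ so that $C\eta=2^{-1/\delta}$, and iterate:
\[
G(2^{-n})\le C_\delta g(0,0)+2^{-n/\delta}\|f\|_{L^\infty}.
\]
Thus $G(\sigma)\le C_\delta g(0,0)$ for some $\sigma\ge c\,g(0,0)^\delta$.

Apply the Schauder estimate in $Q_\sigma$ and return to the variable $v$. For $\ell$ as in the statement,
\[
\ell|\nabla f_t|+\ell^2|\nabla^2f_t|+\ell^{2+\alpha_0}[\nabla^2f_t]_{C^{\alpha_0}}\le C_\delta f_t(v)\quad\text{on }B(v,\ell).
\]
After decreasing $c_\delta$, we have $\ell|\nabla f_t|\le f_t(v)/2$ on this ball and $\ell\le\jp v^{-1}$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:int}}

The moment bound is contained in Lemma \ref{relax}. Distinguishing $|z|\le\ell(v)$ from $|z|>\ell(v)$, Lemma \ref{local} gives
\[
\Omega_t\le C_\delta\big(\ell(v)^{-2}+\ell(w)^{-2}\big).
\]
For $\delta=1/(4p)$ we have $\|\ell^{-2}\|_p\le C_p/\ut$, since $\int\jp v^{2pr}f_t^{1/2}\le C_p$. Hence $\ut\,\|\Omega_t\|_p\le C_p$.

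Now take $\delta=1/4$ and $\eta\in(0,1]$, and let $\mathcal M$ be the Hardy--Littlewood maximal operator. Interpolation on $B(v,\eta\ell)$, where $f$ is comparable to $f(v)$, gives
\begin{align*}
|\nabla u(v)|&\le C(\eta\ell)^{-1}f(v)^{-1/2}\mathcal M(|u|\sqrt f)(v)+C\eta^{\alpha_0}\ell^{-2},\\
\frac{|u(v)-u(w)|}{|z|}&\le|\nabla u(v)|+C\eta^{\alpha_0}\ell^{-2}+(\eta\ell)^{-1}(|u(v)|+|u(w)|).
\end{align*}
Put $\omega(t)=\sqrt{\ut}\,\|u_t\|_2$. Since $\|u_t\|_2^2=I(f_t)-3$, we have $\omega\le C\sqrt{\ut}$. The Cauchy--Schwarz inequality and the boundedness of $\mathcal M$ on $L^2$ give
\[
\ut\,\|\Omega_t\|_1\le C(\eta^{-1}\omega+\eta^{\alpha_0}).
\]
Optimizing in $\eta$ and interpolating with the bound on $\|\Omega_t\|_{2p}$, we find
\[
\|\Omega_t\|_p\le C_p\,\ut^{-1}\omega(t)^{c_p}\quad\text{for some }c_p\in(0,1).
\]
This is integrable on $(0,1)$. For $t\ge1$, Lemma \ref{relax} gives
\[
\omega^4\le\int\jp v^{-3}|u|^2f\int\jp v^3|u|^2f\le C\D_t(u).
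\]
By \eqref{Hthm}, Jensen's inequality and Lemma \ref{relax}, $\int_n^{n+1}\omega^{c_p}\le C_pn^{-2}$. \qed

\subsection{The Initial Layer}

\begin{lemma}\label{hell}
For $0\le s\le t\le s+1$ we have $\int(\sqrt{f_t}-\sqrt{f_s})^2\le C(t-s)^{9/10}$.
\end{lemma}

\begin{proof}
By continuity we may assume $s>0$. Write $\partial_tf=\nabla\cdot(fy)$, where $y=\bar au-\bar av-\bar b$. By \eqref{holder}, $|y|\le C\jp v^4(1+|u|)$ and $u\cdot y\ge-C\jp v^4|u|$. Since $\|u_s\|_2\le C$,
\[
\frac{\ud}{\ud t}\int\sqrt{f_sf_t}=\frac14\int\sqrt{f_sf_t}\,(u_t-u_s)\cdot y_t\ge-C\big\|\jp v^4(1+|u_t|)\big\|_2 .
\]
By H\"older's inequality and Proposition \ref{prop:int},
\[
\|\jp v^4u_t\|_2\le C\|u_t\|_2^{4/5}\|u_t\|_4^{1/5}\le C\ut^{-1/10}.
\]
Integration in time concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:layer}]
If $\jp v\le\tau^{-1/(2r_0)}$ and $s\le\tau$, then $\rho_0(s,v)=c\sqrt s$. So \eqref{harnack} gives $f((1-c^2)s,v)\le Cf(s,v)$. Iterating $O(K\log N)$ times, we find $s\le N^{-3(K+1)}$ and $R=N^{C_K}$ such that $f_s(v)\le Rf_\tau(v)$ for all these $v$.

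Put $\tilde f=\min(f_0,Rf_\tau)$. By Lemma \ref{hell} and the moment bounds,
\[
\|f_0-\tilde f\|_{L^1}\le\|f_0-f_s\|_{L^1}+\int_{\jp v>\tau^{-1/(2r_0)}}f_s\le CN^{-K-1}.
\]
Choose $\beta\in(0,1]$, depending only on $K$, such that $R^\beta\le N^{1/2}$. For $0\le x\le R$ we have
\[
x^{1+\beta}\le1+(1+\beta)(x-1)+CR^\beta(\sqrt x-1)^2 ,
\]
as one sees by treating $x\le4$ and $x>4$ separately. Apply this to $x=\tilde f/f_\tau$. Since $\int\tilde f\le1$ and $|\sqrt{\tilde f}-\sqrt{f_\tau}|\le|\sqrt{f_0}-\sqrt{f_\tau}|$,
\[
\int\tilde f^{1+\beta}f_\tau^{-\beta}\le1+CN^{1/2}\tau^{9/10}\le1+C/N .
\]
H\"older's inequality now gives
\[
\int\Phi f_0^{\otimes N}\le N\|f_0-\tilde f\|_{L^1}+\int\Phi\tilde f^{\otimes N}\le CN^{-K}+C\Big(\int\Phi^{1+1/\beta}f_\tau^{\otimes N}\Big)^{\beta/(1+\beta)},
\]
and $\Phi^{1+1/\beta}\le\Phi^2$.
\end{proof}

\section{Entropic Chaos}\label{sec:ent}

In this section $F=F_N(t)$ and $\nu=f_{t^*}^{\otimes N}$.

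\begin{lemma}\label{expect}
For every $K$ there are $Q\ge8$ and $C$ such that, for every measurable $X$,
\[
\int|X|F\le C\|X\|_{L^Q(\nu)}+CN^{-K}\|X\|_{L^2(F)}.
\]
\end{lemma}

\begin{proof}
Use Theorem \ref{thm:transfer} with $2K$, and take $Q=\max(8,2/\theta)$. We may assume $\|X\|_{L^Q(\nu)}=1$. Then $F(|X|>y)\le Cy^{-2}$ for $1\le y\le N^K$. Integrate this bound on $\{|X|\le N^K\}$, and use the Cauchy--Schwarz inequality on the complement.
\end{proof}

First take $X=N^{-1}\sum\jp{v_i}^m$, with $m\ge2$. It is at most $(\sum\jp{v_i}^2)^{m/2}$, whose law is conserved, so $\|X\|_{L^2(F)}\le C_mN^{m/2}$. Lemma \ref{expect} with $K=m$ gives
\begin{equation}\label{momN}
\sup_{N,t}\int\jp v^mF_{N,1}(t)<\infty\quad\text{for all }m.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:ent}]
Let $X=\log_+(F/\nu)$. Markov's inequality gives $\nu(X>y)\le e^{-y}$, so $\|X\|_{L^Q(\nu)}\le C_Q$. By \eqref{knownN}, Lemma \ref{lower} and $t^*\ge\tau$, we have $X\le C\tau^{-1}\sum\jp{v_i}^r$. Hence $\|X\|_{L^2(F)}\le CN^3$ by \eqref{momN}. Lemma \ref{expect} with $K=3$ yields
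\[
H(F|\nu)\le\int XF\le C .
\]
By superadditivity, $H(F_{N,k}(t)|f_{t^*}^{\otimes k})\le Ck/N$. Lemma \ref{hell} gives
\[
\|f_t^{\otimes k}-f_{t^*}^{\otimes k}\|_{L^1}\le2\sqrt k\,\|\sqrt{f_t}-\sqrt{f_{t^*}}\|_{L^2}\le C\sqrt{k/N}.
\]
The $L^1$ estimate follows from Pinsker's inequality.

It remains to treat $t<1/N$ when $f_0\ge g_0:=e^{-C\jp v^n}$. We may assume $n\ge7$. By \eqref{known} and \eqref{holder},
\[
\frac{\bar a:\nabla^2g_0}{g_0}\ge c|v|^2\jp v^{2n-7}-C\jp v^{n+1}\ge-C'.
\]
As $\bar c\le0$, the function $g_s=e^{-C's}g_0$ is a subsolution of the linear equation solved by $f$. By Kato's inequality, $\int(g_s-f_s)_+$ is nonincreasing, so $f_s\ge g_s$.

Consequently $\phi=\log(f_{t^*}/f_t)$ satisfies $|\phi|\le C\jp v^n$. For $j\ge2$, elementary inequalities for the logarithm give
\[
\int\phi f_{t^*}+\int|\phi|^jf_{t^*}\le C_j\int\jp v^{jn}\big(\sqrt{f_{t^*}}-\sqrt{f_t}\big)^2\le C_j(\tau^{9/10})^{2/3}\le\frac{C_j}N,
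\]
where we used H\"older's inequality and Lemma \ref{hell}. Note that $\int\phi f_{t^*}\ge0$. By Rosenthal's inequality, $X=\sum\phi(v_i)$ is bounded in every $L^Q(\nu)$, and $\|X\|_{L^2(F)}\le CN$. Lemma \ref{expect} gives
\[
H(F|f_t^{\otimes N})=H(F|\nu)+\int XF\le C .\qedhere
\]
\end{proof}

The Hellinger distances of $F_{N,1}(t)$ to $f_{t^*}$ and to $f_t$ are thus $O(N^{-1/2})$. With the moment bounds, this gives
\begin{equation}\label{wTV}
\int\jp v^m\big(|F_{N,1}(t)-f_t|+|F_{N,1}(t)-f_{t^*}|\big)\le C_mN^{-1/2}.
\end{equation}

\section{Sharp Rate for the Marginals}\label{sec:rate}

\subsection{Correlation Estimates}

\begin{lemma}\label{corr}
For all $k$ and $m$ we have $\int\jp{(v_1,\dots,v_k)}^m|F_{N,k}-F_{N,1}^{\otimes k}|\le C_{k,m}/N$.
\end{lemma}

\begin{proof}
Let $\varphi$ be symmetric and bounded by the weight. Take its Hoeffding decomposition $\varphi=\sum_{S\subset\{1,\dots,k\}}\varphi_{|S|}(v_S)$ with respect to $f_{t^*}$, in which $\varphi_n$ is centered in each variable. The terms with $n\le1$ have the same integral under the two measures.

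For $n\ge2$, the integral $\int\varphi_nF_{N,n}$ is the mean under $F_N$ of the average of $\varphi_n$ over all $n$-tuples. This degenerate $U$-statistic has norm $O(N^{-n/2})$ in each $L^Q(f_{t^*}^{\otimes N})$; see \cite[Section 2]{GLZ}. By Lemma \ref{expect} and \eqref{momN}, $\int\varphi_nF_{N,n}=O(1/N)$. Finally, \eqref{wTV} gives
\[
\int\varphi_nF_{N,1}^{\otimes n}=\int\varphi_n(F_{N,1}-f_{t^*})^{\otimes n}=O(N^{-n/2}).\qedhere
\]
\end{proof}

We also need a version for singular kernels.

\begin{lemma}\label{twobody}
There are $p<\infty$ and $c_1\in(0,1)$ with the following property. Let $h$ be symmetric, with $|h|\le(1+|z|^{-1})\Xi$ and $0\le\Xi\le B(\jp v+\jp w)^m$. Then, with $h^\circ$ and $\|\cdot\|_p$ taken relative to $f_t$,
\[
N\Big|\int h^\circ F_{N,2}(t)\Big|+\Big|\int hF_{N,2}(t)\Big|\le C_m\big(\|\Xi\|_p+N^{-c_1}B\big).
\]
\end{lemma}

\begin{proof}
We first bound the first term with $f_{t^*}$ as reference density. Let $Q$ be given by Lemma \ref{expect} with $K=4$. Put $p=6Q$, $\varrho=N^{-1-1/(2Q)}$, $h'=h\mathbf 1_{|z|>\varrho}$ and $h''=h-h'$. By H\"older's inequality,
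\[
\|h'(v,\cdot)\|_2\le C\|\Xi(v,\cdot)\|_8,\qquad\|h'\|_Q\le C\varrho^{-1+5/(2Q)}\|\Xi\|_p\le CN^{1-2/Q}\|\Xi\|_p .
\]
So \eqref{GLZ2} gives $\|U[h']\|_Q\le C\|\Xi\|_p$. Also $\|U[h']\|_{L^2(F_N)}\le CN^3B$. By Lemma \ref{expect},
\[
\frac{N-1}2\Big|\int(h')^\circ F_{N,2}\Big|=\Big|\int U[h']F_N\Big|\le C\|\Xi\|_p+\frac{CB}N .
\]

By \eqref{knownN}, superadditivity of the Fisher information and Hardy's inequality,
\begin{equation}\label{hardy}
\int|v_1-v_2|^{-2}F_{N,2}\le I(f_0).
\end{equation}
On $\{|z|\le\varrho\}$ we have $|z|^{-1}\le\varrho^{1-\eta}|z|^{-2+\eta}$. Take $\eta=1/(8Q)$ and use H\"older's inequality with \eqref{hardy} and \eqref{momN}. This gives $\int|h''|F_{N,2}\le CBN^{-1-1/(4Q)}$. The other terms of $(h'')^\circ$ contribute $O(B\varrho^2)$, since $f$ is bounded.

We now change the reference density. Put $d=f_{t^*}-f_t$. Passing from $f_{t^*}$ to $f_t$ changes $\int h^\circ F_{N,2}$ by
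\[
2\iint h\,(F_{N,1}-f_t)\otimes d-\iint h\,d\otimes d .
\]
Lemma \ref{hell} and the Cauchy--Schwarz inequality give
\[
\Big|\int h(v,w)d(w)\ud w\Big|\le CB\jp v^m\tau^{9/20},\qquad\int\jp v^m|d|\le C\tau^{9/20}.
\]
By \eqref{wTV}, the change is $O(BN^{-5/4})$. Likewise, $\|\Xi\|_p$ changes by at most $CB\tau^{9/(20p)}$. This bounds the first term.

For the second term, use
\[
\int hF_{N,2}=\int h^\circ F_{N,2}+2\int h_1(F_{N,1}-f_t)+h_0,
\]
together with \eqref{wTV}, $|h_1|\le CB\jp v^m$ and $|h_0|\le C\|\Xi\|_p$.
\end{proof}

\subsection{The Linearized Dual Equation}

For a function $\phi$ on $\R^3$, let $K_\phi=L_{12}(\phi(v)+\phi(w))$. Then $|K_\phi|\le C|z|^{\gamma+2}\Omega[\nabla\phi]$, and $K_\pi=0$ for all $\pi\in\mathcal I:=\operatorname{span}(1,v,|v|^2)$. We have
\[
\int K_\phi f_t(w)\ud w=\mathcal A_t\phi+\mathcal B_t\phi,
\]
where
\[
\mathcal A_t\phi=\bar a:\nabla^2\phi+2\bar b\cdot\nabla\phi,\qquad\mathcal B_t\phi=a*(f_t\nabla^2\phi)-2b*(f_t\nabla\phi).
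\]

To prove Theorem \ref{thm:rate}, we may assume that $m\ge3$ and that $\alpha\le\min(\alpha_0,1/4)$. We write $\tn\phi=\|\phi\|_{2+\alpha/2,m+r}$, with $r$ large. In the rest of this section, constants may depend on $\alpha$ and $m$.

\begin{lemma}[Interpolation]\label{interp}
For every $p\in[1,\infty)$ there is $c_p\in(0,1)$ such that, for all $t\ge0$,
\[
\|\phi\|_p+\|\nabla\phi\|_p+\|\Omega[\nabla\phi]\|_p\le C_p\|\phi\|_2^{c_p}\tn\phi^{1-c_p}.
\]
\end{lemma}

\begin{proof}
Normalize $\tn\phi=1$. All these norms are then bounded, for every $p$. By H\"older's inequality, it suffices to bound each quantity, for one value of $p$, by a positive power of $\|\phi\|_2$.

An integration by parts and $I(f_t)\le C$ give $\|\nabla\phi\|_2^2\le C\|\phi\|_4$. If $\phi_\eta$ is a mollification of $\phi$ at scale $\eta\le1$, we get in the same way
\[
\|\nabla^2\phi\|_2^2\le\int\nabla^2\phi:\nabla^2\phi_\eta\,f_t+C\eta^{\alpha/2}\le C\eta^{-1}\|\nabla\phi\|_4+C\eta^{\alpha/2}.
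\]
Splitting at $|z|=\eta$, the difference quotient of $\nabla\phi$ has norm $\|\cdot\|_1$ at most $C\eta+2\eta^{-1}\|\nabla\phi\|_1$. Optimize in $\eta$ in both estimates.
\end{proof}

\begin{prop}\label{psi}
Let $T>0$ and $\|\varphi\|_{\alpha,m}\le1$. The problem
\[
\partial_t\psi+\mathcal A_t\psi+\mathcal B_t\psi=0\quad\text{on }[0,T),\qquad\psi_T=\varphi,
\]
has a solution with the following property. There are $\pi_t\in\mathcal I$ and an exponent $n$, independent of $T$, such that for $x=T-t$ and all $K$,
\[
\tn{\psi_t-\pi_t}\le C\big(x^{-1+\alpha/4}+x^n\big),\qquad\|\psi_t-\pi_t\|_2\le C_K(1+x)^{-K}.
\]
\end{prop}

\begin{proof}
\emph{Step 1: existence.} We have
\[
\mathcal A_t|v|^2=4\int|z|^\gamma(|w|^2-|v|^2)f_t(w)\ud w\le8\int_{|w|\ge|v|}|z|^{\gamma+1}|w|f_t(w)\ud w\le C,
\]
and $\bar a:v\otimes v=\int|z|^\gamma|z\times w|^2f_t(w)\ud w\le C\jp v^3$. Hence $\mathcal A_t\jp v^j\le C_j\jp v^{j-1}$ for $j\ge2$. The diffusion generated by $\mathcal A_t$ therefore does not explode, and its backward propagator satisfies
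\[
\mathcal P_{t,s}\jp\cdot^j\le C_j(1+s-t)^j\jp v^j .
\]
For $s-t\le1$, the mean square displacement from $v$ is at most $C\jp v^6(s-t)$. So
\[
|\mathcal P_{t,s}\phi-\phi|(v)\le C\|\phi\|_{\alpha,m}\jp v^{m+3}(s-t)^{\alpha/2}.
\]
Apply the interior Schauder estimate to $\mathcal P_{\cdot,s}\phi-\phi(v)$, in the frame of size $c\min(\sqrt{s-t},\jp v^{-r_0})$ at $(t,v)$, using the later half of the frame. This gives, for all $t<s$,
\begin{equation}\label{smooth}
\tn{\mathcal P_{t,s}\phi}\le C\,k(s-t)\|\phi\|_{\alpha,m},\qquad k(x):=x^{-1+\alpha/4}+x^m .
\end{equation}

The kernels $a$ and $b$ are homogeneous with degrees in $[-2,3]$, so locally they map $L^6$ into $C^{1/4}$. Thus
\begin{equation}\label{Bbound}
\|\mathcal B_t\phi\|_{\alpha,3}\le C\big(\|\nabla\phi\|_6+\|\nabla^2\phi\|_6\big)\le C\tn\phi .
\end{equation}
Since $k$ is locally integrable, Picard iteration solves
\begin{equation}\label{duhamel}
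\psi_t=\mathcal P_{t,T}\varphi+\int_t^T\mathcal P_{t,s}\mathcal B_s\psi_s\ud s,
\end{equation}
with $\tn{\psi_t}\le Cx^{-1+\alpha/4}$ for $x\le1$. The solution satisfies the equation in time-integrated form. As $t\to T$, it converges to $\varphi$ locally uniformly, with a polynomial bound.

\emph{Step 2: energy estimate.} For $\pi\in\mathcal I$, the function $\phi=\psi-\pi$ solves the same equation. Let $\Sigma=\phi(v)+\phi(w)$. Symmetrizing and integrating by parts,
\begin{align*}
\frac{\ud}{\ud t}\int\phi^2f&=-\iint\Sigma\,(L_{12}\Sigma)\,ff+\frac12\iint(\phi(v)^2+\phi(w)^2)E_t\,ff\\
&=\D_t(\nabla\psi)-\iint\phi(v)\phi(w)E_t\,ff\ \ge\ \D_t(\nabla\psi)-\|E_t\|_2\int\phi^2f .
\end{align*}
Recall that $\|E_t\|_2\le C\Theta_8(t)$ is integrable on $(0,\infty)$. Taking $\pi=0$ gives $\|\psi_t\|_2\le C$.

Let $\pi_t$ minimize $\|\psi_t-\pi\|_2$ over $\mathcal I$. Its coefficients are bounded, because $f_t$ is bounded and has bounded energy. Put
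\[
y(x)=\|\psi_t-\pi_t\|_2^2\,\exp\Big(-\int_t^T\|E_s\|_2\ud s\Big).
\]
Using the energy inequality with $\pi=\pi_{T-x}$, we obtain for $x<x'$
\begin{equation}\label{ymono}
y(x')+c\int_{T-x'}^{T-x}\D_s(\nabla\psi_s)\ud s\le y(x).
\end{equation}

\emph{Step 3: polynomial growth.} By \eqref{smooth}, \eqref{Bbound}, \eqref{duhamel}, Lemma \ref{interp} and $\|\psi_s\|_2\le C$,
\[
\tn{\psi_t}\le Ck(x)+C\int_t^Tk(s-t)\tn{\psi_s}^{1-c_6}\ud s .
\]
For $x\ge1$, the supremum $G$ of $\tn{\psi_s}$ over $1\le T-s\le x$ therefore satisfies $G\le Cx^{m+1}(1+G^{1-c_6})$. This proves the first bound, with $n=(m+1)/c_6$.

\emph{Step 4: decay.} Let $1\le x\le T/2$, so that $t\ge x$, and let $R=x^{1/6}$. Lemma \ref{coer} with $X=\nabla\psi_t$ provides $\pi\in\mathcal I$ such that $\phi=\psi_t-\pi$ satisfies
\[
\int\jp v^{-3}|\nabla\phi|^2f_t\le C\D_t(\nabla\psi_t).
\]
We fix the additive constant by $\int_{B_R}\phi M=0$. By Step 3, $\D_t(\nabla\psi_t)\le Cx^{2n}$. So the coefficients of $\pi$ are $O(x^n)$, and $\tn\phi\le Cx^n$.

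By Lemma \ref{relax}, restricting the integrals below to $B_R$ or exchanging $f_t$ and $M$ costs $O(x^{-K})$ for every $K$. The Poincar\'e inequality on $B_R$ thus gives
\[
y(x)\le\int\phi^2f_t\le\int_{B_R}|\nabla\phi|^2f_t+C_Kx^{-K}\le Cx^{1/2}\D_t(\nabla\psi_t)+C_Kx^{-K}.
\]
Average over $[x,2x]$ and use \eqref{ymono}:
\[
y(2x)\le Cx^{-1/2}y(x)+C_Kx^{-K}\qquad(1\le x\le T/4).
\]
By iteration, $y(x)\le C_K(1+x)^{-K}$ for $x\le T/2$. The monotonicity of $y$ extends this to $x\le T$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rate}}

Consider first $k=1$, and let $\psi$ be given by Proposition \ref{psi}. The weak forms of \eqref{master} and \eqref{landau} are
\[
\frac{\ud}{\ud t}\int\phi F_{N,1}=\frac{N-1}{2N}\int K_\phi F_{N,2},\qquad\frac{\ud}{\ud t}\int\phi f=\frac12\iint K_\phi\,ff .
\]
By \eqref{momN} and \eqref{hardy}, they may be tested with $\psi$. Since $\partial_t\psi=-\int K_\psi f(w)\ud w$, we obtain
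\begin{equation}\label{bias}
\frac{\ud}{\ud t}\int\psi_t(F_{N,1}-f)=\frac12\int K_{\psi_t}^\circ F_{N,2}-\frac1{2N}\int K_{\psi_t}F_{N,2}.
\end{equation}

Apply Lemma \ref{twobody} to $h=K_{\psi_t}=K_{\psi_t-\pi_t}$, with
\[
\Xi=C(\jp v+\jp w)^3\,\Omega[\nabla(\psi_t-\pi_t)].
\]
By Proposition \ref{psi} and Lemma \ref{interp}, we may take $B=C(x^{-1+\alpha/4}+x^n)$, and
\[
\|\Xi\|_p\le C\min\big(x^{-1+\alpha/4},x^{-2}\big).
\]
Let $\beta=c_1/(n+1)$. The integral of the absolute value of \eqref{bias} over $0\le x\le\min(T,2N^\beta)$ is then at most
\[
\frac CN\big(1+N^{-c_1}N^{\beta(n+1)}\big)\le\frac CN .
\]

If $T\le2N^\beta$, this proves the estimate, because $F_{N,1}(0)=f_0$. Otherwise we integrate \eqref{bias} from $t=T-N^\beta\ge1$, and we must bound the boundary term. The conservation laws give $\int\pi_t(F_{N,1}(t)-f_t)=0$. Apply Lemma \ref{expect} with $K=4$ to $N^{-1}\sum(\psi_t-\pi_t)(v_i)$:
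\[
\Big|\int\psi_t(F_{N,1}(t)-f_t)\Big|\le C\|\psi_t-\pi_t\|_Q+CN^{-4}\tn{\psi_t-\pi_t}\le\frac CN .
\]
The last step uses Proposition \ref{psi} and Lemma \ref{interp} at $x=N^\beta$. This settles the case $k=1$.

For general $k$, Lemma \ref{corr} allows us to replace $F_{N,k}$ with $F_{N,1}^{\otimes k}$. Write $F_{N,1}^{\otimes k}-f^{\otimes k}$ as a telescopic sum of $k$ terms. In each term, integrating $\varphi$ in the other $k-1$ variables produces a function of one variable with norm $\|\cdot\|_{\alpha,m}$ at most $C\|\varphi\|_{\alpha,m}$. The first assertion follows. The bound in $W_1$ is then a consequence of Kantorovich duality, and the bound on $F_{N,k}-F_{N,1}^{\otimes k}$ is Lemma \ref{corr}.

Finally, let $|\varphi|\le1$ on $\R^3$, and let $\varphi_\eta$ be its mollification at scale $\eta=1/N$. The Fisher information bounds give $\|\nabla F_{N,1}\|_{L^1}+\|\nabla f\|_{L^1}\le C$. Therefore, for $\delta\in(0,1)$,
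\[
\Big|\int\varphi(F_{N,1}-f)\Big|\le C\eta+\frac{C_\delta}N\|\varphi_\eta\|_{\delta,0}\le C_\delta N^{-1+\delta}.
\]
Together with Lemma \ref{corr}, this proves the last estimate. \qed

\end{document}
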